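\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator*{\Avg}{\mathbb{E}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\big)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\makeatletter
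\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title[The distribution of Eisenstein Hecke algebras]{The distribution of Eisenstein Hecke algebras of definite quaternion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge5$ and $N\equiv1\pmod p$ be primes. Mazur's Eisenstein Hecke algebra belongs to the definite quaternion algebra of discriminant $N$. We let the discriminant run over the multiples of $N$, prime to $p$, for which the $p$-part of the mass is unchanged. On an explicit set of natural density greater than $0.99$ the Eisenstein ideal is principal, and we prove that on this set the Hecke algebra is distributed like the quotient of $\Z_p\lb y\rb$ by a random power series with constant term $N-1$. In particular its rank is $d$ with probability $(p-1)/p^d$, which is the law proposed by Wake and Wang-Erickson for prime level, and every possible Newton polygon occurs with positive density. The results are unconditional.
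\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix primes $p\ge5$ and $N\equiv1\pmod p$, and put $t=v_p(N-1)$. Mazur \cite{Mazur} proved that the Eisenstein completion $\bT^0$ of the cuspidal Hecke algebra of weight $2$ and level $N$ has the form $\Z_p\lb y\rb/(F)$, where $y$ generates the Eisenstein ideal and $F(0)=N-1$. He asked what else can be said in general about its rank and its Newton polygon. Wake and Wang-Erickson \cite{WWE} expressed both through a sequence of Massey products. They then asked whether these products are uniformly random \cite[\S1.7]{WWE}, in which case the rank would equal $d$ with probability $(p-1)/p^d$.

The ring $\bT^0$ is also a Hecke algebra for the definite quaternion algebra of discriminant $N$, whose mass is $(N-1)/12$. In this paper we vary the quaternion algebra while keeping the $p$-part of the mass fixed. We prove the predicted law in this family, for every $p\ge 5$ and every $d$. More precisely, we find the distribution of the isomorphism class of the Hecke algebra.

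\subsection{The family}
Call a prime $\ell$ \emph{admissible} if $\ell\not\equiv0,1\pmod p$. Let $\cD$ be the set of products of an even number of distinct admissible primes. Densities are natural densities, with $\cD$ ordered by size.

For $D\in\cD$, consider the newforms $\mathbf f$ of weight $2$ and level $\Gamma_0(ND)$, with coefficients in $\overline{\Z}_p$, such that $a_\ell(\mathbf f)\equiv\ell+1$ modulo the maximal ideal for all primes $\ell\nmid pND$, and $a_\ell(\mathbf f)=1$ for all $\ell\mid D$. Let $\bT^0_D\subset\prod_{\mathbf f}\overline{\Z}_p$ be the $\Z_p$-algebra generated by the elements $T_\ell=(a_\ell(\mathbf f))_{\mathbf f}$ for $\ell\nmid pND$. Its rank is the number of these newforms. Let $I_D$ be the ideal generated by the elements $T_\ell-\ell-1$. The ring $\bT_1^0$ is Mazur's \cite[Prop.~4.2.4]{WWE}.

Up to isomorphism, there is a unique non-split extension of Galois modules
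\[
0\to\F_p\to\bar V\to\F_p(1)\to0
\]
that is unramified outside $pN$ and split at $p$. It splits uniquely at each admissible prime. Let $\Sel_D\subset H^1(\Q,\bar V)$ consist of the classes that are finite-flat at $p$, come from $H^1(\Q_N,\F_p)$ at $N$, lie in $H^1(\Q_\ell,\F_p(1))$ at each $\ell\mid D$, and are unramified elsewhere. Its dimension turns out to be odd. We call $D$ \emph{regular} if $\dim\Sel_D=1$. For example, $D=1$ is regular.

\begin{thm}\label{thm:structure}
For every $D\in\cD$ we have $\bT^0_D/I_D\cong\Z/p^t\Z$. If $D$ is regular, then $I_D$ is principal. The regular elements of $\cD$ have density
\[
\prod_{j\ge1}(1-p^{-2j-1})>0.99 .
\]
\end{thm}

\subsection{The distribution of the Hecke algebra}
Let $a_1,a_2,\dots$ be independent Haar-random elements of $\Z_p$, and put
\[
\bT_{\mathrm{rand}}=\Z_p\lb y\rb/(N-1+a_1y+a_2y^2+\cdots).
\]
The following is our main result.

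\begin{thm}\label{thm:main}
Let $\mathcal C$ be any set of isomorphism classes of pairs consisting of a finite flat $\Z_p$-algebra and an ideal in it. Then
\[
\lim_{X\to\infty}\frac{\#\{D\le X\text{ regular}:(\bT^0_D,I_D)\in\mathcal C\}}{\#\{D\le X\text{ regular}\}}
=\mathrm{Prob}\big((\bT_{\mathrm{rand}},(y))\in\mathcal C\big).
\]
\end{thm}

The limit depends on $N$ only through $t$. In particular, it does not depend on the rank at level $N$.

\subsection{Ranks, Newton polygons and Hecke fields}

\begin{cor}\label{cor:main}
In the following statements, densities are taken among the regular $D$.
\begin{enumerate}[leftmargin=2em]
\item For each $d\ge1$, we have $\mathrm{rank}_{\Z_p}(\bT^0_D)=d$ with density $(p-1)/p^d$.
\item Let $P\in\Z_p[y]$ be a separable distinguished polynomial with $v_p(P(0))=t$. Then $(\bT^0_D,I_D)\cong(\Z_p[y]/(P),(y))$ with positive density.
\item Suppose that $t=1$, and let $K/\Q_p$ be a finite totally ramified extension with discriminant $p^{d_K}$. Then $\bT^0_D$ is isomorphic to the valuation ring of $K$ with density
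\[
\frac{1-1/p}{p^{d_K}\cdot\#\mathrm{Aut}(K/\Q_p)} .
\]
\end{enumerate}
\end{cor}

By (2), the only restrictions on these Hecke algebras, and hence on their Newton polygons, are the ones Mazur found at prime level.

\subsection{What is not proved}
The question in \cite{WWE} is posed for $D=1$ and varying $N$. We do not settle it in that form: our argument uses $k+1$ prime factors of the level to control the $k$-th coefficient of $F$. We also do not determine $\bT^0_D$ for the irregular $D$, which have density less than $1/(p^3-p)$.

\subsection{Relation to earlier work}
At prime level, Merel \cite{Merel} and Lecouturier \cite{Lec} gave explicit criteria for rank one and rank two; see also Lang--M\"uller--Palvannan \cite{LMP}. Calegari--Emerton \cite{CE} brought deformation theory to the problem. The Eisenstein ideal of squarefree level is studied in \cite{WWEsq}. We know of no earlier family of Eisenstein Hecke algebras over $\Q$ in which the law $(p-1)/p^d$ was established for all $d$. For irreducible residual representations, Khare--Ramakrishna \cite{KR} realized prescribed totally ramified valuation rings as deformation rings at specially chosen auxiliary levels.

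Several of our tools are borrowed. The Eisenstein congruences come from Eichler's mass formula, as in Martin \cite{Martin}. Our $R=\bT$ argument is a simple case of the method of Berger--Klosin \cite{BK}. Alternating matrices arise for the same reason as in the work of Poonen--Rains \cite{PR} and Klagsbrun--Mazur--Rubin \cite{KMR}. Most importantly, we use an idea from Smith's work on $2^\infty$-class groups \cite{Smith}: the alternating sum of a higher invariant over a cube of primes is governed by a Frobenius element. We apply it to non-abelian deformations, and combine it with the box norm inequality \cite{Gowers}.

\subsection{Outline of the proof}

\subsubsection{One presentation for all levels}
We form the deformation ring of $\bar V$ in which \emph{all} admissible primes up to $X$ may ramify. It is a quotient of a power series ring with one variable $x_\ell$ for each such prime. In that power series ring we choose a series $f_\ell$ expressing the Steinberg condition at $\ell$, and a relation $g$ with constant term $N-1$. Each $\bT^0_D$ with $D\le X$ regular is obtained by specializing these same series. The equations $f_\ell=0$ cut out a formal curve, and $F$ is the restriction of $g$ to that curve.

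The choices are not canonical. But they are made once for all $D$, so the coefficient of a monomial in $f_\ell$ or $g$ depends only on $\ell$ and on the primes occurring in the monomial.

\subsubsection{The linear terms}
The linear parts of the $f_\ell$ form an alternating matrix. We show that it is equidistributed, by the Chebotarev density theorem and a large sieve. This gives the density of the regular $D$, and the distribution of the first coefficient of $F$.

\subsubsection{The higher terms}
Most contributions to the $k$-th coefficient of $F$ are non-linear in some prime, and we cannot compute them. However, we can almost always find primes $\ell_0,\dots,\ell_k$ dividing $D$ such that only one contribution involves all of them. It is a unit times the coefficient of $x_{\ell_1}\cdots x_{\ell_k}$ in $f_{\ell_0}$. The Cauchy--Schwarz inequality removes the other contributions. What remains is read off from the Frobenius at $\ell_0$ in a Galois representation over $(\Z/p^t\Z)[\epsilon_1,\dots,\epsilon_k]/(\epsilon_i^2)$, and this representation has large image because $\mathfrak{sl}_2$ is perfect.

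\subsection{Notation and conventions}
\begin{itemize}[leftmargin=2em]
\item We write $O=\Z/p^t\Z$. The $p$-adic cyclotomic character is $\kappa$. Its reduction modulo $p$, and the Teichm\"uller lift of that, are both written $\omega$. We fix a generator of $\Z_p(1)$.
\item We fix an admissible prime $q$ that is not a $p$-th power modulo $N$. Let $\log:(\Z/N\Z)^\times\onto O$ be the homomorphism with $\log q=1$. We also view it as a character of $G_\Q$.
\item The letter $Q$ denotes a finite set of admissible primes containing $q$, and also their product.
\item The symbol $\Avg$ denotes an average. Implied constants, and the small positive constant $\delta$, may depend on $p,N,q$ and on the order $k$ under consideration.
\end{itemize}

\subsubsection{Galois groups}
All our Galois representations and $1$-cocycles factor through the Galois group $\cG$ over $\Q$ of the maximal pro-$p$ extension of $\Q(\zeta_p)$. Fix a subgroup $\Delta\subset\cG$ of order $p-1$ inside the inertia group of a decomposition group $G_p$. A cocycle is \emph{normalized} if it vanishes on $\Delta$. Every class in $H^1$ has a normalized representative. Let $b_\ell$ be the normalized Kummer cocycle of a prime $\ell$, with values in $O(1)$.

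For $\ell\ne p$, the image in $\cG$ of a decomposition group $G_\ell$ is topologically generated by a Frobenius element $\phi_\ell$ and a generator $\tau_\ell$ of inertia, with $\phi_\ell\tau_\ell\phi_\ell^{-1}=\tau_\ell^\ell$. We choose $\tau_\ell$ so that $b_\ell(\tau_\ell)=1$. By the Schur--Zassenhaus theorem, we can choose $G_\ell$ so that the prime-to-$p$ part $s_\ell$ of $\phi_\ell$ lies in $\Delta$. If $\ell$ is admissible and $\rho|_\Delta=\omega\oplus1$, then $\rho(\phi_\ell)$ is diagonal, since it commutes with $\rho(s_\ell)$.

\part{Deformation rings and the Eisenstein Hecke algebra}

In this part we construct the series $f_\ell$ and $g$, and use them to present $\bT^0_D$.

\section{Calculations in Galois cohomology}

In this section we compute the linear terms of the presentation.

\subsection{The representation $\rho_0$}
We use the following result of Wake and Wang-Erickson \cite[(6.1.1), Thm.~6.1.2, Lem.~6.2.1]{WWE}.

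\begin{prop}\label{prop:c}
There is a cocycle $c:G_\Q\to O(-1)$ that vanishes on $G_p$, is unramified outside $N$, and has $c(\tau_N)=1$. For any finite $\Z_p$-module $M$, the cocycles with values in $M(-1)$ having the first two properties are the cocycles $c\cdot m$ with $m\in M[p^t]$.
\end{prop}

We choose $\phi_N$ so that $c(\phi_N)=0$. Let $V=Oe_1\oplus Oe_2$ be the space of
\[
\rho_0=\begin{pmatrix}\kappa&0\\ \kappa c&1\end{pmatrix}:G_\Q\to\GL_2(O).
\]
Then $\bar V=V/pV$. The cocycle $c$ vanishes on $G_\ell$ for every admissible $\ell$, because $\rho_0(\phi_\ell)$ is diagonal.

We write a cocycle with values in $V$ as $\xi=(b,d)$. Here $b$ is a cocycle with values in $O(1)$, and a given $b$ occurs if and only if $c\cup b=0$ in cohomology. Since $V^\Delta=V^{G_\Q}$, each class has exactly one normalized representative. The function $d$ is a homomorphism on $G_p$. For admissible $\ell$ it is also a homomorphism on $G_\ell$, and is unramified because $\ell\not\equiv1\pmod p$. By \cite[Lem.~6.2.1]{WWE}, $\xi$ is finite-flat at $p$ exactly when $b|_{G_p}$ is the Kummer class of a unit and $d|_{G_p}$ is unramified.

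\subsection{An alternating matrix}
Let $\cS_Q$ be the module of normalized cocycles $\xi=(b,d)$ that are unramified outside $pNQ$, are finite-flat at $p$, and have $b(\tau_N)=0$. Define linear forms on $\cS_Q$ by
\begin{equation}\label{eq:coords}
x_\ell=b(\tau_\ell),\quad f_\ell=d(\phi_\ell)\quad(\ell\in Q,\ \ell\ne q),\qquad x_q=d(\phi_q),\quad f_q=b(\tau_q).
\end{equation}
Note the exchange of roles at $q$.

\begin{lem}\label{lem:basis}
The map $(x_\ell)_{\ell\in Q}:\cS_Q\to O^Q$ is an isomorphism, and $b|_{G_N}=0$ for all $(b,d)\in\cS_Q$. There is also a normalized cocycle $\beta=(b_\beta,d_\beta)$, unramified outside $pNq$ and finite-flat at $p$, with $b_\beta|_{G_N}=c|_{G_N}$ and $d_\beta(\phi_q)=0$.
\end{lem}

\begin{proof}
The map $\Z[1/pNQ]^\times\otimes O\to\prod_{v\mid pNQ}\Q_v^\times\otimes O$ is injective. So by Poitou--Tate duality, a class in $H^2(\Z[1/pNQ],O)$ vanishes if it vanishes locally. Since $c$ vanishes on $G_v$ for $v\mid pQ$, the class $c\cup b$ vanishes if and only if it vanishes at $N$. In that case $d$ exists, and is unique up to a character $G_\Q\to O$ unramified outside $pN$. Hence exactly one choice of $d$ is unramified at $p$ and has a prescribed value at $\phi_q$.

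For $\cS_Q$, the candidates for $b$ are the sums $\sum_{\ell\in Q}n_\ell b_\ell$, where $n_\ell=b(\tau_\ell)$. At $N$, such a $b$ is unramified and $c$ is totally ramified. So the cup product vanishes if and only if $b|_{G_N}=0$, that is, $\sum n_\ell\log\ell=0$. This equation determines $n_q$ and leaves the other $n_\ell$ free.

For $\beta$, take $b_\beta=b_N+nb_q$, with $n$ chosen so that $b_\beta(\phi_N)=0$. Then $b_\beta=c$ on $G_N$, and the cup product vanishes at $N$ because $p$ is odd.
\end{proof}

Let $\xi_\ell=(b_{\xi_\ell},d_{\xi_\ell})$ be the basis of $\cS_Q$ dual to the $x_\ell$. The cocycle $\xi_\ell$ is independent of $Q$ and unramified outside $pNq\ell$, and $\xi_q=(0,\log)$. Put
\[
A_{\ell\ell'}=f_\ell(\xi_{\ell'}),\qquad \psi_\ell=d_{\xi_\ell}(\phi_N).
\]

\begin{lem}\label{lem:reciprocity}
The matrix $(A_{\ell\ell'})$ is alternating. There is a unit $u\in O^\times$ such that $\psi_\ell=u\,d_\beta(\phi_\ell)$ for all admissible $\ell\ne q$.
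\end{lem}

\begin{proof}
The determinant $V\times V\to O(1)$ defines cup products $\xi\cup\xi'\in H^2(\Q,O(1))$, whose local invariants sum to zero. For finite-flat classes, the invariant at $p$ vanishes. At an admissible prime $\ell$, the class of $b$ is $b(\tau_\ell)b_\ell$. So by local class field theory the invariant at $\ell$ is
\[
\pm\big(b(\tau_\ell)d'(\phi_\ell)+b'(\tau_\ell)d(\phi_\ell)\big),
\]
with a sign independent of $\ell$. If $\xi=\xi'\in\cS_Q$, the invariant at $N$ vanishes, since $b|_{G_N}=0$. Thus $\sum_\ell x_\ell f_\ell=0$ on $\cS_Q$, which is the first claim.

Now pair $\xi_\ell$ with $\beta$. The invariant at $q$ is zero, and the invariant at $\ell$ is $\pm d_\beta(\phi_\ell)$. The invariant at $N$ is, up to sign, that of $d_{\xi_\ell}\cup c$. The cup product on $\Hom(G_N,O)\cong O^2$ is perfect and alternating, so this is a fixed unit times $d_{\xi_\ell}(\phi_N)$.
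\end{proof}

For $D\in\cD$, let $\Sigma$ be the set of prime factors of $D$, with $q$ added if $q\nmid D$ and removed if $q\mid D$. It has odd cardinality. Let $A_D=(A_{\ell\ell'})_{\ell,\ell'\in\Sigma}$.

\begin{cor}\label{cor:selmer}
We have $\Sel_D\cong\ker(A_D\bmod p)$.
\end{cor}

\begin{proof}
Take $Q$ divisible by $D$. Lemma \ref{lem:basis} holds, with the same proof, for $\bar V$ in place of $V$. In the resulting space, $\Sel_D$ is defined by $f_\ell=0$ for $\ell\in\Sigma$ and $x_\ell=0$ for $\ell\notin\Sigma$.
\end{proof}

We record one more fact, for use with the Chebotarev density theorem.

\begin{lem}\label{lem:sigma0}
Let $\xi$ be a non-trivial $O$-linear combination of $\beta$ and the $\xi_\ell$. Then there is $\sigma_0\in\ker\rho_0$ such that $\xi(\sigma_0)$ is a non-zero multiple of $e_2$.
\end{lem}

\begin{proof}
The set $\xi(\ker\rho_0)$ is a submodule of $V$. Applying $\tau_N-1$ shows that every non-zero submodule meets $Oe_2$ non-trivially, so it suffices to show that $\xi(\ker\rho_0)\ne0$. If some $\xi_\ell$ with $\ell\ne q$ occurs in $\xi$, then $\xi(\tau_\ell)\ne0$.

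Otherwise it suffices to show that $b_\beta$ and $\log$ are each non-zero modulo $p$ on $\ker\rho_0$. Let $\Q(\rho_0)$ be the field cut out by $\rho_0$. The group $\Delta$ acts on the composition factors of $\Gal(\Q(\rho_0)/\Q(\zeta_p))$ by $1$ or $\omega^{-1}$, never by $\omega$. This proves the claim for $b_\beta$. The maximal abelian subfield of $\Q(\rho_0)$ is $\Q(\zeta_{p^t})$, which proves it for $\log$.
\end{proof}

\section{The deformation ring}

In this section we present the deformation ring in which all primes of $Q$ may ramify.

\subsection{Construction of $R_Q$}
Let $R_Q$ be the universal ring for lifts $\rho:\sigma\mapsto\sm{a_\sigma}{b_\sigma}{c_\sigma}{d_\sigma}$ of $\rho_0\bmod p$ that are unramified outside $pNQ$ and satisfy the following closed conditions:
\begin{enumerate}[leftmargin=2em]
\item $\det\rho=\kappa$, $\rho|_\Delta=\omega\oplus1$, and $c_{\tau_N}=1$;
\item $\rho|_{G_p}$ is finite-flat;
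\item $\tr\,\rho(\tau_N)=2$;
\item $\rho(\tau_\ell)=\sm1*01$ for all $\ell\in Q$.
\end{enumerate}
By the connected-\'etale sequence and the choice of $\Delta$, the restriction $\rho|_{G_p}$ is upper triangular, and $\sigma\mapsto d_\sigma$ is an unramified character of $G_p$.

Let $\fI\subset R_Q$ be the ideal generated by all $b_\sigma$ and $d_\sigma-1$. Define elements $x_\ell,f_\ell\in\fI$ by \eqref{eq:coords}, with $b_\sigma$ and $d_\sigma-1$ in place of $b(\sigma)$ and $d(\sigma)$. The tame relation at $\ell\in Q$ gives $b_{\tau_\ell}(d_{\phi_\ell}^2-1)=0$, so $x_\ell f_\ell=0$.

\begin{prop}\label{prop:linear}
We have $R_Q/\fI=O$ and $\rho\equiv\rho_0\pmod{\fI}$. The $x_\ell$ generate $\fI$, and in $\fI/\fI^2$ we have
\[
f_\ell=\sum_{\ell'\in Q}A_{\ell\ell'}x_{\ell'},\qquad N-1=\sum_{\ell\in Q}\psi_\ell x_\ell .
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:c} to $\kappa(\sigma)^{-1}c_\sigma$ in the finite quotients of $R_Q/\fI$. It shows that $p^t=0$ and $\rho=\rho_0$ in $R_Q/\fI$. Since $\rho_0$ satisfies (1)--(4), universality gives $R_Q/\fI=O$.

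Put $z=d_{\tau_N}-1$. Conditions (1) and (3) give
\[
n:=\rho(\tau_N)-1=\begin{pmatrix}-z&-z^2\\1&z\end{pmatrix},\qquad n^2=0 .
\]
In particular $b_{\tau_N}\in\fI^2$. The tame relation reads $\rho(\phi_N)n=Nn\rho(\phi_N)$. So in the basis $e_1,ne_1$, the matrix $\rho(\phi_N)$ is lower triangular, with diagonal entries of the form $\alpha,N\alpha$. Its determinant is $N$ and $\alpha$ is residually $1$, so $\alpha=1$. The second coordinate of $\rho(\phi_N)ne_1=Nne_1$ is $d_{\phi_N}-zc_{\phi_N}=N$. Since $c(\phi_N)=0$, we have $c_{\phi_N}\in\fI$. Hence
\begin{equation}\label{eq:atN}
d_{\phi_N}-1\equiv N-1\pmod{\fI^2}.
\end{equation}

For $\lambda\in\Hom(\fI/\fI^2,O)$, the function $\xi_\lambda(\sigma)=(\lambda(b_\sigma),\lambda(d_\sigma-1))$ is a normalized cocycle with values in $V$. Its second coordinate is unramified at $p$. Its first coordinate is the pushout by $\lambda$ of the subquotient
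\[
(\fI e_1+R_Qe_2)/(\fI^2e_1+\fI e_2)
\]
of $\rho$, which is a finite-flat extension of $O$ by $(\fI/\fI^2)(1)$. Therefore $\xi_\lambda\in\cS_Q$.

If $\lambda$ kills every $x_\ell$, then $\xi_\lambda=0$ by Lemma \ref{lem:basis}, and so $\lambda=0$. Hence the $x_\ell$ generate $\fI$. The two stated identities hold after applying any $\lambda$, by \eqref{eq:atN} and the definitions of $A$ and $\psi$. So they hold in the $O$-module $\fI/\fI^2$.
\end{proof}

\subsection{Generators and relations}\label{subsec:series}
Let $\Lambda=\Z_p\lb x_\ell:\ell\in Q\rb$, and let $J$ be the kernel of the surjection $\Lambda\to R_Q$. By Proposition \ref{prop:linear}, we can choose lifts of the $f_\ell$ to $\Lambda$, again written $f_\ell$, and an element $g\in J$, of the form
\begin{equation}\label{eq:series}
f_\ell=\sum_{\ell'}A_{\ell\ell'}x_{\ell'}+(\text{degree}\ge2),\qquad
g=N-1-\sum_\ell\psi_\ell x_\ell+(\text{degree}\ge2).
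\end{equation}
Here $A_{\ell\ell'}$ and $\psi_\ell$ are lifted to $\Z_p$ in any way. For each $Q$ we fix one such choice.

The next proposition is a local-to-global presentation in the style of B\"ockle \cite{Bockle}. What matters is that the bound is uniform.

\begin{prop}\label{prop:relations}
There is an integer $m$, independent of $Q$, such that $J$ is generated by the elements $x_\ell f_\ell$ together with $m$ further elements $h_1,\dots,h_m$.
\end{prop}

\begin{proof}
Let $\fg$ be the trace-zero adjoint of $\bar V$, and let $Q'=Q\smallsetminus\{q\}$. The localization sequence in \'etale cohomology is
\begin{multline*}
H^1(\Z[1/pNQ],\fg)\to\bigoplus_{\ell\in Q'}\Hom(I_\ell,\fg)^{G_\ell}\to H^2(\Z[1/pNq],\fg)\\
\to H^2(\Z[1/pNQ],\fg)\to\bigoplus_{\ell\in Q'}H^2(\Q_\ell,\fg),
\end{multline*}
where $I_\ell$ is the inertia group. The middle term $H$ is finite and independent of $Q$.

Start with $J'=\m_\Lambda J+(x_\ell f_\ell:\ell\in Q)$, and put $B=\Lambda/J'$ and $W=J/J'$. We will enlarge $J'$ inside $J$ three times, each time by a bounded number of generators, keeping the notation $B$ and $W$. Note that any element of $H\otimes W$ can be killed by adding $\dim H$ generators.

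First, for $\ell\in Q'$, the assignment
\[
\phi_\ell\mapsto\begin{pmatrix}\ell(1+f_\ell)^{-1}&0\\0&1+f_\ell\end{pmatrix},\qquad
\tau_\ell\mapsto\begin{pmatrix}1&x_\ell\\0&1\end{pmatrix}
\]
lifts $\rho|_{G_\ell}$ to $B$. So the obstruction to lifting $\rho$ to $B$, with determinant $\kappa$ and unramified outside $pNQ$, comes from $H\otimes W$. We kill it, and obtain a lift $\tilde\rho$. After conjugation, $\tilde\rho|_\Delta=\omega\oplus1$.

Second, $\tilde\rho|_{G_\ell}$ differs from the displayed lift by a cocycle. Restricting to inertia, we get an element of $\bigoplus_{Q'}\Hom(I_\ell,\fg)^{G_\ell}\otimes W$. We kill its image in $H\otimes W$. After twisting $\tilde\rho$ by a normalized global cocycle, we then have $\tilde\rho(\tau_\ell)=\sm1{x_\ell}01$ for all $\ell\in Q'$.

Third, we impose on $\tilde\rho$ the conditions (1)--(3), the condition (4) at $q$, and the equation $\tilde d_{\phi_q}-1=x_q$. This takes a bounded number of equations, because finite-flatness is defined by a finitely generated ideal in the lifting ring of $\bar V|_{G_p}$. The equations hold in $R_Q$, so they lie in $W$.

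Now $\tilde\rho$ induces a map $R_Q\to B$ sending $x_\ell$ to $x_\ell$ for all $\ell\in Q$. Hence $J'=J$, and Nakayama's lemma completes the proof.
\end{proof}

\section{$R=\bT$}

In this section we fix $D\in\cD$, and a set $Q$ divisible by $D$.

\subsection{The map $R_Q\to\bT^0_D$}

\begin{prop}\label{prop:RtoT}
We have $\bT^0_D/I_D=O$. There is a surjection $R_Q\onto\bT^0_D$ that maps $\fI$ onto $I_D$, kills $f_\ell$ for $\ell\in\Sigma$, and kills $x_\ell$ for $\ell\notin\Sigma$.
\end{prop}

\begin{proof}
Consider the class set of a maximal order in the definite quaternion algebra of discriminant $ND$. Eichler's formula says that the sum of its weights $1/e_i$ is $\prod_{\ell\mid ND}(\ell-1)/12$, where each $e_i$ divides $12$. This sum has valuation $t$. Let $M$ be the module of $\Z_p$-valued functions $h$ on the class set with $\sum h(i)/e_i=0$. By the Jacquet--Langlands correspondence, the Hecke eigensystems on $M$ are those of the newforms of level $ND$. For $\ell\mid D$, the coefficient $a_\ell$ corresponds to the permutation of the class set given by the two-sided prime above $\ell$. The constant function $1$ defines an element of order $p^t$ in $M/p^tM$. It is fixed by these permutations, and $T_\ell$ acts on it by $\ell+1$. Hence $\bT^0_D/I_D$ surjects onto $O$.

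Write $\bT=\bT^0_D$. Let $\rho:\cG\to\GL_2(\bT[1/p])$ be the product of the representations attached to the newforms, in a basis for which $\rho|_\Delta=\omega\oplus1$. Its trace lies in $\bT$ and is congruent to $\kappa+1$ modulo $I_D$. Using the idempotents of $\Z_p[\Delta]$, we find that $a_\sigma,d_\sigma\in\bT$, and that
\[
a_\sigma\equiv\kappa(\sigma),\qquad d_\sigma\equiv1,\qquad b_\sigma c_\tau=a_{\sigma\tau}-a_\sigma a_\tau\equiv0\pmod{I_D}.
\]
Every stable lattice is finite-flat at $p$, so $\rho|_{G_p}$ is upper triangular. For $\ell\mid D$, the restriction $\rho|_{G_\ell}$ is an extension of $1$ by $\kappa$, because $a_\ell(\mathbf f)=1$. The action of $s_\ell$ shows that it is upper triangular. Also, $\rho(\tau_N)$ is unipotent.

Let $C$ be the finitely generated $\bT$-module spanned by the $c_\sigma$. Each $\lambda\in\Hom_\bT(C,\F_p)$ gives a cocycle $\omega(\sigma)^{-1}\lambda(c_\sigma)$ as in Proposition \ref{prop:c}, so $\lambda$ is determined by $\lambda(c_{\tau_N})$. Therefore $c_{\tau_N}$ generates $C$. It is invertible in $\bT[1/p]$, since the representations attached to newforms are irreducible. After a diagonal conjugation, $c_{\tau_N}=1$. Then $c_\sigma\in\bT$ and $b_\sigma\in I_D$ for all $\sigma$, and $\rho$ is a lift of $\rho_0\bmod p$ satisfying (1)--(4).

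The resulting map $R_Q\to\bT$ is surjective because the traces generate $\bT$. It kills the stated elements, because $d_{\phi_\ell}=1$ for $\ell\mid D$ and $\rho$ is unramified at the other primes of $Q$. It maps $\fI$ into $I_D$, and it does so surjectively because $\tr\,\rho\equiv\kappa+1\pmod\fI$. Finally, $\bT/I_D$ is a quotient of $R_Q/\fI=O$.
\end{proof}

\subsection{The power series $F$}\label{subsec:F}
Assume that $D$ is regular. Write $\Sigma=\{\ell_1<\dots<\ell_n\}$, and index everything by $1,\dots,n$. Set $x_\ell=0$ for $\ell\notin\Sigma$, so that $f_1,\dots,f_n$ and $g$ become elements of $\Z_p\lb x_1,\dots,x_n\rb$.

By Corollary \ref{cor:selmer}, $\ker(A_D\bmod p)$ is spanned by one vector $\bar v$. Let $j$ be the largest index with $\bar v_j\ne0$, and let $A'$ be $A_D$ with row and column $j$ deleted. Then $A'$ is invertible. Indeed, suppose that $\bar u_j=0$ and that $A_D\bar u$ vanishes outside coordinate $j$. Pairing with $\bar v$ shows that $A_D\bar u=0$, and so $\bar u=0$.

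Let $v\in O^n$ be the vector with $v_j=1$ for which $A_Dv$ vanishes outside coordinate $j$. Since $v^{\mathsf T}A_Dv=0$, we have $A_Dv=0$, and $v$ spans $\ker A_D$. Define the row vector
\[
w=(\psi_i)_{i\ne j}\,(A')^{-1}.
\]
By the implicit function theorem, the equations $x_j=y$ and $f_i=0$ $(i\ne j)$ have a unique solution $x(y)\in(y\Z_p\lb y\rb)^n$. Put
\[
F(y)=g(x(y))=N-1+F_1y+F_2y^2+\cdots .
\]

\begin{thm}\label{thm:RT}
If $D$ is regular, then $(\bT^0_D,I_D)\cong(\Z_p\lb y\rb/(F),(y))$.
\end{thm}

\begin{proof}
Proposition \ref{prop:RtoT} gives a surjection $\Z_p\lb y\rb/(F)\onto\bT^0_D$ that maps $(y)$ onto $I_D$. Since $\bT^0_D$ is finite and flat, it equals $\Z_p\lb y\rb/(P)$, where $P$ is the characteristic polynomial of $y$. Then $P$ divides $F$. Since $\bT^0_D/I_D=O$, both $P(0)$ and $F(0)$ have valuation $t$. So $F/P$ is a unit.
\end{proof}

Write $h^{[k]}$ for the homogeneous part of degree $k$ of a series $h$.

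\begin{lem}\label{lem:Fk}
For each $e\ge1$, the class of $F_k$ modulo $p^e$ is determined by the coefficients of degree at most $k$ of $f_1,\dots,f_n,g$, taken modulo $p^e$. Modulo $p^t$, we have $F_1=-\sum_i\psi_iv_i$ and
\[
F_k=g^{[k]}(v)+\sum_{i\ne j}w_if_i^{[k]}(v)+E_k\qquad(k\ge2),
\]
where $E_k$ is determined by the coefficients of degree less than $k$, taken modulo $p^t$.
\end{lem}

\begin{proof}
Write $x(y)=\sum_kv^{(k)}y^k$, so that $v^{(1)}$ lifts $v$ and $v^{(k)}_j=0$ for $k\ge2$. Comparing coefficients of $y^k$ shows that $A'v^{(k)}+(f_i^{[k]}(v^{(1)}))_{i\ne j}$ is an integral polynomial in $v^{(1)},\dots,v^{(k-1)}$ and the coefficients of degree less than $k$. Solve for the $v^{(k)}$ inductively and substitute in $g$.
\end{proof}

\part{Equidistribution}

In this part $X$ tends to infinity, and $L=\log\log X$. We take $Q$ to be the set of all admissible primes up to $X$, and use the series \eqref{eq:series} for this $Q$.

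\section{Boxes of primes}

In this section we reduce to a setting in which the prime factors of $D$ vary independently.

\subsection{Typical boxes}
Let $Y_0=\exp(L^3)$. A \emph{block} is the set of admissible primes in an interval $(Y,(1+L^{-2})Y]$, where $Y=Y_0(1+L^{-2})^i$ for some $i\ge0$. It has $\asymp Y/(L^2\log Y)$ elements. We call it \emph{large} if $Y\ge\exp(L^9)$, \emph{lower} if $\log\log Y\in[0.1L,0.3L]$, and \emph{upper} if $\log\log Y\in[0.7L,0.9L]$.

A \emph{box} is the set of products $\ell_1\cdots\ell_r$ with $\ell_i\in P_i$. Here $r$ is even, the $P_i$ are distinct, and each $P_i$ is either a block or a single admissible prime at most $Y_0$. Distinct boxes are disjoint. A box is \emph{typical} if it lies in $[1,X]$, if $r\le2L$, if at most $\sqrt L$ of the $P_i$ are not large blocks, and if at least $L/20$ of them are lower and at least $L/20$ are upper.

\begin{lem}\label{lem:boxes}
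All but a proportion $o(1)$ of the $D\in\cD$ with $D\le X$ lie in a typical box.
\end{lem}

\begin{proof}
By the Selberg--Delange method \cite[Ch.~II.5]{Ten}, the number $\cD(X)$ of such $D$ is asymptotic to a positive constant times $X(\log X)^{-1/(p-1)}$. For any set $E$ of admissible primes up to $X$, and $z\in\{1/2,2\}$, the standard bound for non-negative multiplicative functions \cite[Thm.~III.3.5]{Ten} gives
\[
\sum_{D\le X}z^{\#\{\ell\in E\,:\,\ell\mid D\}}\ll\cD(X)\exp\Big((z-1)\sum_{\ell\in E}1/\ell\Big).
\]
The admissible primes have density between $3/4$ and $1$. So Markov's inequality shows that the four conditions on numbers of prime factors hold for almost all $D$.

The number of $D$ having two prime factors in one block is
\[
\ll\cD(X)\sum_{Y_0<\ell\le X^{1/4}}\frac1{\ell\log\ell}+X\sum_{\ell>X^{1/4}}\frac1{\ell\log\ell}=o(\cD(X)).
\]
Finally, if $r\le2L$ and $D\le X(1+L^{-2})^{-2L}=(1-o(1))X$, then the box of $D$ lies in $[1,X]$.
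\end{proof}

From now on, $D$ is chosen uniformly from a typical box, and all estimates are uniform in the box. The primes $\ell_1<\dots<\ell_n$ of $\Sigma$ are then independent. Each is either constant or uniform in a block.

\subsection{The Chebotarev density theorem}

\begin{lem}\label{lem:cheb}
Let $\Gamma$ be a quotient of $\cG$ of bounded order through which $\omega$ factors, and let $Z$ be the product of the primes that ramify in it. Let $\Phi$ be a bounded class function on $\{\sigma\in\Gamma:\omega(\sigma)\ne1\}$ with mean zero. If $P$ is a block with parameter $Y$, and $\log Y/(\log Z)^2$ is sufficiently large, then
\[
\Avg_{\ell\in P}\Phi(\phi_\ell)\ll\exp(-\delta\sqrt{\log Y}).
\]
\end{lem}

\begin{proof}
The field $K$ with group $\Gamma$ has $\log|\mathrm{disc}\,K|\ll\log Z$. In the stated range, Lagarias--Odlyzko \cite[Thm.~1.3]{LO} count the primes up to $Y$ in each conjugacy class with error $O(Y^{\beta_0}+Y\exp(-\delta\sqrt{\log Y}))$, where $\beta_0$ is a possible simple real zero of $\zeta_K$. By Stark \cite[Thm.~3]{Stark}, such a zero comes from a quadratic subfield. The only quadratic subfield of $K$ is that of $\Q(\zeta_p)$, so $\beta_0$ is bounded away from $1$. Since $L^2\le\log Y$, the result follows.
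\end{proof}

\section{The linear terms}

In this section we show that $A_D$ behaves like a random alternating matrix.

\subsection{A bilinear estimate}
The proof of the following lemma is the classical combination of duality and H\"older's inequality.

\begin{lem}\label{lem:bilinear}
Let $P,P'\subset[1,X]$ be blocks with parameters $Y<Y'$, and let $\chi$ be a non-trivial character of the additive group $O$. For all functions $u,u'$ bounded by $1$,
\[
\Avg_{\ell\in P}\ \Avg_{\ell'\in P'}u(\ell)u'(\ell')\chi(A_{\ell'\ell})\ll\exp(-\delta L^3).
\]
\end{lem}

\begin{proof}
For $\ell\in P$, let $G_\Q$ act on the set $V$ by $\sigma*z=\rho_0(\sigma)z+\xi_\ell(\sigma)$. This action commutes with translation by $Oe_2$. Let $\pi_\ell$ be the resulting representation on the space of complex functions on $V$ on which $Oe_2$ acts by $\chi$. It is monomial of dimension $p^t$, and has conductor $Y^{O(1)}$. For $\ell'\in P'$, the element $\phi_{\ell'}$ fixes exactly one coset of $Oe_2$, and translates it by $A_{\ell'\ell}e_2$. Hence $\tr\,\pi_\ell(\phi_{\ell'})=\chi(A_{\ell'\ell})$.

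The commutator $[\tau_N,\tau_\ell]$ acts on $\pi_\ell$ by the scalar $\chi(1)\ne1$, and acts trivially on $\pi_{\tilde\ell}$ for $\tilde\ell\ne\ell$. So the monomial representation $\pi_\ell\otimes\bar\pi_{\tilde\ell}$ has no invariants. Its $L$-function is therefore a product of entire Hecke $L$-functions.

Let $\lambda_\ell$ be the completely multiplicative function equal to $\tr\,\pi_\ell(\phi_{\ell'})$ at primes $\ell'\ne\ell$ exceeding a large constant, and to zero at the other primes. The Dirichlet series of $\lambda_\ell\bar\lambda_{\tilde\ell}$ is the $L$-function of $\pi_\ell\otimes\bar\pi_{\tilde\ell}$ times an Euler product that is bounded for $\mathrm{Re}(s)\ge3/4$. Shifting the contour to this line, and using the convexity bound, gives
\[
\sum_a\lambda_\ell(a)\bar\lambda_{\tilde\ell}(a)e^{-a/Z}\ll Z^{3/4}Y^{O(1)}\qquad(\ell\ne\tilde\ell).
\]
For $\ell=\tilde\ell$, the sum is $\ll Z(\log Z)^{O(1)}$. By duality, for any complex numbers $\alpha_a$,
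\[
\sum_{\ell\in P}\Big|\sum_{a\le Z}\alpha_a\lambda_\ell(a)\Big|^2\ll\big(Z(\log Z)^{O(1)}+Z^{3/4}Y^{O(1)}\big)\sum_a|\alpha_a|^2 .
\]
Put $B_\ell=\sum_{\ell'\in P'}u'(\ell')\lambda_\ell(\ell')$, and apply this inequality to $B_\ell^\nu$ with $Z=(2Y')^\nu$. Here $\nu$ is a constant, chosen so large that the first term dominates, and $|\alpha_a|\le\nu!$. We obtain $\sum_\ell|B_\ell|^{2\nu}\ll Z^2(\log Z)^{O(1)}$. By H\"older's inequality, the average in the lemma is $\ll(\#P)^{-1/2\nu}(\log X)^{O(1)}$. This suffices, since $Y\ge\exp(L^3)$.
\end{proof}

\subsection{The distribution of $A_D$}
Let $T$ be the set of indices $i$ for which $\ell_i$ ranges over a large block, and let $S$ be the set of remaining indices. Then $\#S\le\sqrt L+1$ and $\#T\ge L/10$.

\begin{prop}\label{prop:matrix}
Up to an error $o(1)$ in total variation, the variables $A_{ii'}$ $(i\in T,\ i'<i)$ and $\psi_i$ $(i\in T)$ are uniform in $O$, independent of each other, and independent of the entries of $A_D$ and $\psi$ whose indices all lie in $S$.
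\end{prop}

\begin{proof}
The pair $(A_D,\psi)$ takes $\exp(O(L^2))$ values. So it suffices to show that a non-trivial product of characters of the listed variables, multiplied by a function of $(\ell_i)_{i\in S}$ bounded by $1$, has mean $O(\exp(-\delta L^3))$.

Suppose that the product involves some $A_{ii'}$ with $\ell_{i'}$ non-constant. Fix all the primes other than $\ell_i$ and $\ell_{i'}$, and apply Lemma \ref{lem:bilinear}.

Otherwise, the product splits as a product over $i\in T$ of functions of $\ell_i$. By Lemma \ref{lem:reciprocity}, one of these functions is $\chi(d(\phi_{\ell_i}))$. Here $\chi$ is a faithful character of $O$, and $\xi=(b,d)$ is a non-trivial combination of $\beta$ and of the $\xi_{\ell_{i'}}$ with $\ell_{i'}\le Y_0$. When $\omega(\sigma)\ne1$, the submodule $Oe_2$ maps isomorphically to $V/(\sigma-1)V$. The image of $\xi(\sigma)$ in this quotient is a class function on the quotient of $\cG$ cut out by $(\rho_0,\xi)$, and its value at $\phi_{\ell_i}$ is $d(\phi_{\ell_i})$. Multiplying $\sigma$ on the left by the element $\sigma_0$ of Lemma \ref{lem:sigma0} adds a non-zero constant to this function. So its composite with $\chi$ has mean zero. Now apply Lemma \ref{lem:cheb}, with $\log Z\ll L^4$ and $\log Y\ge L^9$.
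\end{proof}

Recall the vectors $v$ and $w$ of \S\ref{subsec:F}. We call a regular $D$ \emph{$k$-good} if there are distinct indices $i_1,\dots,i_k$ belonging to lower blocks, and an index $i_0$ belonging to an upper block, such that
\begin{equation}\label{eq:good}
v_{i_1},\dots,v_{i_k}\in O^\times,\qquad v_{i_0}=0,\qquad w_{i_0}\in O^\times .
\end{equation}
Within the box, this condition depends only on $(A_D,\psi)$.

\begin{cor}\label{cor:first}
The probability that $D$ is regular tends to $\prod_{i\ge1}(1-p^{-2i-1})$. Conditional on regularity, $F_1\bmod p^t$ is asymptotically uniform, and for each fixed $k$ the probability that $D$ is $k$-good tends to $1$.
\end{cor}

\begin{proof}
We may assume that the variables in Proposition \ref{prop:matrix} are exactly uniform and independent, and that the entries indexed by $S$ are fixed. With probability $1-o(1)$, the $S\times T$ submatrix of $A_D$ has rank $\#S$ modulo $p$. Condition on such a submatrix. Let $U$ be the radical of the form $A_D\bmod p$ restricted to $\F_p^S$, and choose $T_0\subset T$ such that $\F_p^{T_0}$ pairs perfectly with $U$. Then the form is non-degenerate on $\F_p^{S\cup T_0}$, whatever the other entries are.

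Condition also on the rows indexed by $T_0$, and put $T'=T\smallsetminus T_0$. The Schur complement on $T'$ is a uniformly random alternating matrix of odd size $2s+1$, with $s\to\infty$. Over $O$ and over $\F_p$, the kernel of $A_D$ projects isomorphically onto the kernel of this matrix. Such a matrix has corank one modulo $p$ with probability $\prod_{i=1}^s(1-p^{-2i-1})$ \cite{MacW}. This proves the first claim.

Now condition on corank one. By invariance under $\GL(O^{T'})$, the restriction $v|_{T'}$ is, up to scaling, uniform among the vectors that are non-zero modulo $p$. So with probability $1-o(1)$, at least $k$ lower indices have $v_i\in O^\times$, and the set $T''$ of upper indices with $v_i=0$ has size $\gg L$. Given $A_D$, the vector $w\bmod p$ is uniform on an affine subspace of codimension $\#S$. It therefore vanishes on $T''$ with probability at most $p^{\#S-\#T''}=o(1)$.

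Finally, the index $j$ lies in $T$, so $\psi_j$ is uniform and independent of everything else. Hence $F_1=-\sum\psi_iv_i$ is uniform.
\end{proof}

\section{The higher terms}

In this section we prove the key estimate. For $h\in\Lambda$ and a set $B\subset Q$, write $h[B]\in O$ for the coefficient of $\prod_{\ell\in B}x_\ell$ in $h$, reduced modulo $p^t$.

Fix $k\ge1$, distinct lower blocks $P_1,\dots,P_k$, and an upper block $P_0$. In this section only, $\ell_i$ denotes an element of $P_i$. For $\boldsymbol\ell=(\ell_1,\dots,\ell_k)$ and $B\subset\{1,\dots,k\}$, put $\boldsymbol\ell_B=\{\ell_i:i\in B\}$. We study the function
\[
\mu(\ell_0;\boldsymbol\ell)=f_{\ell_0}[\{\ell_1,\dots,\ell_k\}].
\]

\subsection{Governing representations}
Let $h_1,\dots,h_m$ be as in Proposition \ref{prop:relations}. The \emph{colour} of $\boldsymbol\ell$ is the list of all the values
\[
h_a[\boldsymbol\ell_B]\quad(1\le a\le m),\qquad f_{\ell_i}[\boldsymbol\ell_B]\quad(1\le i\le k,\ i\notin B),
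\]
as $B$ runs over the non-empty subsets of $\{1,\dots,k\}$. The number of colours is bounded independently of $X$.

A \emph{cube} is a choice of primes $\ell_i^0,\ell_i^1\in P_i$ for $1\le i\le k$. Its vertices are the tuples $\boldsymbol\ell^\nu=(\ell_i^{\nu_i})_i$ for $\nu\in\{0,1\}^k$. It is \emph{non-degenerate} if $\ell_i^0\ne\ell_i^1$ for all $i$. Put
\[
\partial\mu(\ell_0)=\sum_{\nu}(-1)^{|\nu|}\mu(\ell_0;\boldsymbol\ell^\nu).
\]

\begin{prop}\label{prop:governing}
Suppose that a cube is non-degenerate and that all its vertices have the same colour. Then for every non-trivial character $\chi$ of $O$,
\[
\Avg_{\ell_0\in P_0}\chi(\partial\mu(\ell_0))\ll\exp(-\delta e^{L/10}).
\]
\end{prop}

\begin{proof}
Let $E=O[\epsilon_1,\dots,\epsilon_k]/(\epsilon_1^2,\dots,\epsilon_k^2)$. Put $\epsilon_B=\prod_{i\in B}\epsilon_i$ and $\epsilon=\epsilon_1\cdots\epsilon_k$. Define $\theta:\Lambda\to E$ by
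\[
x_{\ell_i^0}\mapsto\epsilon_i,\qquad x_{\ell_i^1}\mapsto-\epsilon_i,\qquad x_\ell\mapsto0\ \text{ for all other }\ell .
\]
The coefficient of $\epsilon_B$ in $\theta(h)$ is $\sum_{\nu\in\{0,1\}^B}(-1)^{|\nu|}h[\boldsymbol\ell^\nu_B]$.

We claim that $\theta(J)=0$. The constant term of $h_a$ is divisible by $p^t$, because $R_Q/\fI=O$. The other coefficients of $\theta(h_a)$ are alternating sums of equal terms, so $\theta(h_a)=0$. For $\ell\in\{\ell_i^0,\ell_i^1\}$, the same argument shows that $\theta(f_\ell)\in\epsilon_iE$, so $\theta(x_\ell f_\ell)=0$. For all other $\ell$ we have $\theta(x_\ell)=0$. The claim now follows from Proposition \ref{prop:relations}.

Thus $\theta$ gives a lift $\rho_\theta:\cG\to\GL_2(E)$ of $\rho_0$. It is unramified outside $pNq$ and the $2k$ primes of the cube. For $\sigma$ with $\omega(\sigma)\ne1$, let $\lambda(\sigma)\in E$ be the eigenvalue of $\rho_\theta(\sigma)$ that lifts $1$. Then $\lambda(\phi_{\ell_0})=1+\theta(f_{\ell_0})$. So $\partial\mu(\ell_0)$ is the coefficient of $\epsilon$ in $\lambda(\phi_{\ell_0})$.

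We next show that the image $\Gamma$ of $\rho_\theta$ contains $1+\epsilon\,\mathfrak{sl}_2(O)$. For non-empty $B$, consider the matrices $Z\in M_2(E)$ with $1+\epsilon_BZ\in\Gamma$, and let $\fg_B\subset\mathfrak{sl}_2(O)$ be the set of their reductions modulo $(\epsilon_1,\dots,\epsilon_k)$. This is a subgroup, stable under conjugation by the image of $\rho_0$. The element $\rho_\theta(\tau_{\ell_i^0})$ shows that $\sm0100\in\fg_{\{i\}}$. The conjugates of this matrix under the powers of $\rho_0(\tau_N)=\sm1011$ span $\mathfrak{sl}_2(O)$, so $\fg_{\{i\}}=\mathfrak{sl}_2(O)$. The group commutator of $1+\epsilon_BZ$ and $1+\epsilon_iZ'$ is $1+\epsilon_B\epsilon_i[Z,Z']$. Since $\mathfrak{sl}_2(O)$ is perfect, induction gives $\fg_B=\mathfrak{sl}_2(O)$ for all $B$.

Let $\Pi$ be the projector onto the fixed line of $\rho_0(\sigma)$, along its other eigenline. Multiplying $\rho_\theta(\sigma)$ by $1+\epsilon Z$ adds $\epsilon\,\tr(Z\Pi)$ to $\lambda(\sigma)$. The linear form $Z\mapsto\tr(Z\Pi)$ on $\mathfrak{sl}_2(O)$ is surjective, since it sends $2\Pi-1$ to $1$. Hence the coefficient of $\epsilon$ in $\lambda(\sigma)$ is exactly equidistributed on $\{\sigma\in\Gamma:\omega(\sigma)\ne1\}$. We conclude by Lemma \ref{lem:cheb}, with $\log Z\ll e^{0.3L}$ and $\log Y\ge e^{0.7L}$.
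\end{proof}

\subsection{Independence from functions of fewer primes}

\begin{thm}\label{thm:quasi}
Let $u_0,\dots,u_k$ be functions on $P_0\times\dots\times P_k$, bounded by $1$, such that $u_i$ does not depend on $\ell_i$. Then for every non-trivial character $\chi$ of $O$,
\[
\Avg_{\ell_0,\boldsymbol\ell}\ \chi(\mu(\ell_0;\boldsymbol\ell))\,u_0u_1\cdots u_k\ll\exp(-\delta e^{L/10}).
\]
\end{thm}

\begin{proof}
There are boundedly many colours, and the colour does not depend on $\ell_0$. So we may assume that $u_0$ is supported on a single colour.

Apply the Cauchy--Schwarz inequality $k$ times, where the $i$-th application duplicates $\ell_i$ and discards $u_i$. This bounds the $2^k$-th power of the absolute value of the average by
\[
\Avg_{\text{cubes}}\ \prod_\nu|u_0(\boldsymbol\ell^\nu)|\cdot\Big|\Avg_{\ell_0}\chi(\partial\mu(\ell_0))\Big| .
\]
Only cubes whose vertices all have the same colour contribute. The degenerate cubes form a proportion at most $\sum_{i=1}^k1/\#P_i\ll\exp(-\delta e^{L/10})$ of all cubes. Proposition \ref{prop:governing} applies to the others.
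\end{proof}

\section{Main result}

In this section we combine the results of the two parts.

\subsection{Random power series}
The coefficients of $F$ depend on our choices, and we control them only modulo $p^t$. The following lemma shows that this is enough.

\begin{lem}\label{lem:normal}
Let $F=N-1+\sum_{k\ge1}F_ky^k\in\Z_p\lb y\rb$.
\begin{enumerate}[leftmargin=2em]
\item The ideal $(F)$ has a unique generator $N-1+\sum\gamma_ky^k$ with $\gamma_k\in\{0,\dots,p^t-1\}$. The classes of $F_1,\dots,F_{k-1}$ modulo $p^{kt}$ determine $\gamma_1,\dots,\gamma_{k-1}$, and also $\gamma_k-F_k\bmod p^t$.
\item If $\Z_p\lb y\rb/(F)$ is finite flat and reduced, then the isomorphism class of the pair $(\Z_p\lb y\rb/(F),(y))$ is determined by finitely many of the $\gamma_k$.
\item For the series defining $\bT_{\mathrm{rand}}$, the $\gamma_k$ are independent and uniform. Conditional on rank $d$, its distinguished polynomial is Haar-distributed among those of degree $d$ whose constant term has valuation $t$. In particular, $\bT_{\mathrm{rand}}$ is almost surely finite flat and reduced.
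\end{enumerate}
\end{lem}

\begin{proof}
(1) If the generator is $(1+\sum U_ky^k)F$, then
\[
\gamma_k=F_k+\sum_{0<i<k}U_iF_{k-i}+(N-1)U_k .
\]
This determines $\gamma_k$ and $U_k$ recursively. By induction, the given classes determine $\gamma_i$ and $U_i\bmod p^{(k-i)t}$ for $i<k$.

(2) Let $B=\Z_p\lb y\rb/(F)$. Since $B$ is reduced, $F'(y)$ divides a power of $p$ in $B$. Suppose that $\tilde F\equiv F\pmod{y^k}$, with $k$ large. Newton's method gives a root $\tilde y\in B$ of $\tilde F$ with $\tilde y\equiv y\pmod{p^{t+1}}$. Since $p^t\in yB$, the element $\tilde y$ is a unit multiple of $y$. So $y\mapsto\tilde y$ defines a surjection $\Z_p\lb y\rb/(\tilde F)\to B$ that respects the ideals. It is an isomorphism because the ranks agree.

(3) The first claim follows from (1). Let $P$ be distinguished of degree $d$, and let $e\ge1$. A Haar-random element of $\Z_p\lb y\rb$ generates the ideal $(P)$ modulo $p^e$ with probability $(1-1/p)p^{-de}$, which does not depend on $P$. Condition on the constant term having valuation $t$, and rescale by a unit of $\Z_p$.
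\end{proof}

\subsection{Completion of the proofs}

\begin{prop}\label{prop:digits}
Fix $k\ge1$, and let $D$ be uniform among the regular elements of a typical box. Then the tuple $(\gamma_1,\dots,\gamma_k)$ attached to $F$ is asymptotically uniform.
\end{prop}

\begin{proof}
The case $k=1$ is contained in Corollary \ref{cor:first}. Let $k\ge2$, and let $\cJ$ be the list of all coefficients of degree less than $k$ of $f_1,\dots,f_n,g$, taken modulo $p^{kt}$. It determines whether $D$ is regular and whether $D$ is $k$-good. By Lemmas \ref{lem:Fk} and \ref{lem:normal}, it also determines $\gamma_1,\dots,\gamma_{k-1}$ and $\gamma_k-F_k\bmod p^t$. By induction and Corollary \ref{cor:first}, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{\cJ_0}\Big|\Avg_D\ \mathbf 1_{\cJ=\cJ_0}\,\chi(F_k)\Big|=o(1)
\end{equation}
for every non-trivial character $\chi$ of $O$. Here $\cJ_0$ runs over the $k$-good values of $\cJ$, and the average is over the whole box. There are $\exp(O(L^k))$ values of $\cJ_0$.

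Fix $\cJ_0$. It determines $v$, $w$ and $E_k$. Choose indices $i_0,\dots,i_k$ as in \eqref{eq:good}, and fix all the primes other than $\ell_{i_0},\dots,\ell_{i_k}$. The series \eqref{eq:series} do not depend on $D$. So the coefficient of a monomial in $g$ depends only on the primes whose variables occur in that monomial. Its coefficient in $f_i$ depends only on those primes and on $\ell_i$.

It follows that each coefficient of degree at most $k$ is independent of at least one of $\ell_{i_0},\dots,\ell_{i_k}$, with $k+1$ possible exceptions. These are the coefficients of $\prod_{b\ne a}x_{i_b}$ in $f_{i_a}$, for $0\le a\le k$. For $a\ne0$, the monomial vanishes at $v$, because $v_{i_0}=0$. So on the event $\cJ=\cJ_0$, Lemma \ref{lem:Fk} gives
\[
F_k\equiv w_{i_0}v_{i_1}\cdots v_{i_k}\,\mu(\ell_{i_0};\ell_{i_1},\dots,\ell_{i_k})+\sum_{a=0}^kH_a\pmod{p^t},
\]
where $H_a$ does not depend on $\ell_{i_a}$. Similarly, $\mathbf 1_{\cJ=\cJ_0}$ is a product of functions each of which omits one of these $k+1$ primes.

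The factor $w_{i_0}v_{i_1}\cdots v_{i_k}$ is a fixed unit. So Theorem \ref{thm:quasi} bounds each term of \eqref{eq:goal} by $O(\exp(-\delta e^{L/10}))$. Summing over $\cJ_0$ proves \eqref{eq:goal}.
\end{proof}

We now deduce the results of the introduction. The first two claims of Theorem \ref{thm:structure} are Proposition \ref{prop:RtoT} and Theorem \ref{thm:RT}. The density follows from Lemma \ref{lem:boxes} and Corollary \ref{cor:first}, and it exceeds $1-1/(p^3-p)\ge119/120$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:normal}, the space of sequences $(\gamma_k)$ is, up to a null set, a countable disjoint union of cylinder sets on each of which the isomorphism class of the pair is constant. By Lemma \ref{lem:boxes} and Proposition \ref{prop:digits}, the proportion of regular $D\le X$ whose sequence lies in a given cylinder tends to the measure of that cylinder. By Theorem \ref{thm:RT}, the lower limit of the ratio in the theorem is therefore at least the stated probability. Applying this also to the complement of $\mathcal C$ gives the limit.
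\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The rank of $\bT_{\mathrm{rand}}$ is the least $d$ for which $a_d$ is a unit. This gives (1). For (2), rescale $P$ to have constant term $N-1$, and apply parts (2) and (3) of Lemma \ref{lem:normal}.

If $t=1$, then conditional on rank $d$ the distinguished polynomial is a Haar-random Eisenstein polynomial of degree $d$. By Serre \cite{Serre}, it defines a given totally ramified field $K$ of degree $d$ with probability $p^{d-1-d_K}/\#\mathrm{Aut}(K/\Q_p)$. Multiplying by $(p-1)/p^d$ gives (3).
\end{proof}

\begin{thebibliography}{WWE21}

\bibitem[BK13]{BK} T.~Berger and K.~Klosin, \emph{On deformation rings of residually reducible Galois representations and $R=T$ theorems}, Math. Ann. 355 (2013).

\bibitem[B\"oc99]{Bockle} G.~B\"ockle, \emph{A local-to-global principle for deformations of Galois representations}, J. Reine Angew. Math. 509 (1999).

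\bibitem[CE05]{CE} F.~Calegari and M.~Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. 160 (2005).

\bibitem[Gow07]{Gowers} W.~T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. 166 (2007).

\bibitem[KR15]{KR} C.~Khare and R.~Ramakrishna, \emph{Lifting torsion Galois representations}, Forum Math. Sigma 3 (2015).

\bibitem[KMR14]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{A Markov model for Selmer ranks in families of twists}, Compos. Math. 150 (2014).

\bibitem[LO77]{LO} J.~C. Lagarias and A.~M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields (Durham, 1975), Academic Press, 1977.

\bibitem[LMP26]{LMP} J.~Lang, K.~M\"uller and B.~Palvannan, \emph{A new perspective on the rank of Mazur's Eisenstein Hecke algebra}, arXiv:2605.04195.

\bibitem[Lec21]{Lec} E.~Lecouturier, \emph{Higher Eisenstein elements, higher Eichler formulas and rank of Hecke algebras}, Invent. Math. 223 (2021).

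\bibitem[Mac69]{MacW} J.~MacWilliams, \emph{Orthogonal matrices over finite fields}, Amer. Math. Monthly 76 (1969).

\bibitem[Mar17]{Martin} K.~Martin, \emph{The Jacquet--Langlands correspondence, Eisenstein congruences, and integral $L$-values in weight 2}, Math. Res. Lett. 24 (2017).

\bibitem[Maz77]{Mazur} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem[Mer96]{Merel} L.~Merel, \emph{L'accouplement de Weil entre le sous-groupe de Shimura et le sous-groupe cuspidal de $J_0(p)$}, J. Reine Angew. Math. 477 (1996).

\bibitem[PR12]{PR} B.~Poonen and E.~Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[Ser78]{Serre} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).

\bibitem[Smi17]{Smith} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

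\bibitem[Sta74]{Stark} H.~M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).

\bibitem[Ten15]{Ten} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.

\bibitem[WWE20]{WWE} P.~Wake and C.~Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. 169 (2020).

\bibitem[WWE21]{WWEsq} P.~Wake and C.~Wang-Erickson, \emph{The Eisenstein ideal with squarefree level}, Adv. Math. 380 (2021).

\end{thebibliography}

\end{document}
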